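\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
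\newcommand{\vp}{\varpi}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Verlinde rings and the fusion category of $D$-branes]
{Verlinde rings determine the fusion category of symmetric $D$-branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Symmetric $D$-branes on a compact, simple, simply connected Lie group $G$ fuse
according to the Verlinde ring. We show that, at all but finitely many levels,
this ring determines the associativity of fusion. Every unitary fusion category
with these fusion rules is the category of positive energy representations of
the loop group, up to a 3-cocycle on the dual of the center of $G$. Every
braided one is such a twist of a quantum group category at a root of unity.
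The main step is the classification of all unitary or braided semisimple
categories with the fusion rules of $G$ itself. The argument is the same for
all Lie types.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a compact, simple, simply connected Lie group. Carey and Wang proved
in \cite{CW} that $Spin^c$ quantization turns the fusion of equivariant bundle
gerbe $D$-branes on $G$ into the product of the Verlinde ring $R_k(LG)$, and
sends the symmetric $D$-branes to its canonical basis. By the theorem of Freed,
Hopkins and Teleman \cite{FHT}, this ring is also a twisted equivariant K-group
of $G$; see \cite{Mei, Loi} for the relation between the two pictures.

These constructions produce a ring with a basis. Chern-Simons theory needs a
fusion category, in which associativity is a system of matrices solving the
pentagon equation. A braiding of $D$-branes is described in
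\cite[Section 6]{CW}, and it is asked in \cite{FHT2} whether the
three-dimensional theory can be built from twisted K-theory (see also
\cite{EP}). Here we treat the uniqueness side of this question: which fusion
categories have $R_k(LG)$ as their Grothendieck ring?

For $SU(2)$ the answer is due to Fr\"ohlich and Kerler \cite{FK}, and for
$SU(n)$ to Kazhdan and Wenzl \cite{KW}. Tuba and Wenzl \cite{TW} classified
braided categories with the fusion rules of the orthogonal and symplectic
groups, and Copeland \cite{Cop} treated ribbon categories for $SO(N)$. For $G_2$
see \cite{MPS, MW}. These proofs rest on explicit diagram algebras for one small
representation. To our knowledge there has been no classification for the spin
groups of large rank or for $F_4, E_6, E_7, E_8$. Without a braiding we know of
none beyond type $A$ and cases of small rank. Drinfeld's rigidity theorem
\cite{Dri} holds in all types, but concerns formal deformations.

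Our approach is to recover the Borel subalgebra of a quantum group from modules
over the sum of all simple objects. For a known quantum group, this is the
description of the quantum flag variety in \cite{LR, BK}.

\subsection{Motivation from physics}

Nothing in this subsection is used in the proofs. The symmetric $D$-branes of
the Wess-Zumino-Witten model are the conjugacy classes labelled by the dominant
weights of level at most $k$. The Verlinde coefficients count the primary open
string states between two such branes. The operator products of these states
are given by the fusing matrices, and their sewing constraint is the pentagon
equation \cite{FFFS}. Our result says that in a unitary theory at large level,
the open string multiplicities fix the fusing matrices up to gauge
transformations and a finite choice of phases.

\subsection{Summary of results}

Let $\g$ be the complexified Lie algebra of $G$, of rank $r$. Let $P\supset Q$
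be the weight and root lattices, $P_+$ the dominant weights, and $\al_i,\vp_i$
the simple roots and fundamental weights. We write
$\la_i=\langle\la,\al_i^\vee\rangle$. The inner product is normalized so that
short roots have square length $2$. Put $d_i=(\al_i,\al_i)/2$, $n_G=\max d_i$
and
\[
\ell_k=n_G(k+h^\vee).
\]

A {\bf category of type $G$}, over an algebraically closed field $\KK$ of
characteristic zero, is a semisimple $\KK$-linear monoidal category with simple
objects $V_\la$, $\la\in P_+$, such that $\End V_\la=\KK$ and tensor products
decompose as they do for $G$. We do not assume that duals exist. A
{\bf unitary} category is a rigid $C^*$-tensor category.

The finite-dimensional $P$-graded modules of the quantum group form a category
$\Rep U_q\g$ of type $G$ when $q=1$ or $q$ is not a root of unity. When $q^2$
has order $\ell_k$, the tilting modules modulo negligible morphisms form a
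fusion category $\cC(\g,q)$ with Grothendieck ring $R_k(LG)$ \cite{AP,Saw}. For
$q=e^{\pi i/\ell_k}$ it is unitary \cite{Wen}, and for large $k$ it is
equivalent to the category $\Rep^k(LG)$ of positive energy representations
\cite{Fin}.

All these categories are graded by $P/Q$, the dual of the center of $G$. For a
3-cocycle $\xi$ on $P/Q$ we write $\cC^\xi$ for $\cC$ with its associator
multiplied by $\xi$ (cf.\ \cite{KW,NY}). Equivalences are monoidal
equivalences.

\begin{maintheorem}
There is an integer $k_0=k_0(G)$ with the following property. Let $k\geq k_0$,
and let $\cC$ be a complex fusion category whose Grothendieck ring, with its
basis, is $R_k(LG)$.
\begin{enumerate}
\item If $\cC$ is unitary, then $\cC\simeq\Rep^k(LG)^\xi$ for some $\xi$.
\item If $\cC$ admits a braiding, then $\cC\simeq\cC(\g,q)^\xi$ for some $\xi$
and some $q$ with $q^2$ of order $\ell_k$.
\end{enumerate}
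\end{maintheorem}

No braiding is assumed in (1). We deduce the Main Theorem from the
corresponding statement at infinite level. In Section 2 we attach to each
simple root a number $\tau_i$, the trace of a product of two $2\times2$
idempotents, and call a category {\bf non-degenerate} if no $\tau_i$ vanishes.

\begin{theorem}\label{thm:generic}
Every non-degenerate category of type $G$ is equivalent to $(\Rep U_q\g)^\xi$
for some $\xi$, where $q=1$ or $q$ is not a root of unity. Every category of
type $G$ which is unitary or admits a braiding is non-degenerate.
\end{theorem}

In particular this determines the representation categories of all compact
quantum groups with the fusion rules of $G$, a problem which goes back to
Woronowicz \cite{Wor} for $SU(n)$ (Corollary \ref{cor:cqg}).

Sections 2--4 prove Theorem \ref{thm:generic}. Section 5 gives a finite
presentation of the category of tilting modules, and Section 6 uses it to pass
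to finite level. That passage is a compactness argument and gives no explicit
value of $k_0$. We also leave open whether rigidity alone implies
non-degeneracy, as it does in type $A$.

\section{Fusion near the Cartan component}

Until the end of Section 4, $\cC$ is a strict category of type $G$. Choose maps
\[
m:V_\la\ot V_\mu\to V_{\la+\mu},\qquad \iota:V_{\la+\mu}\to V_\la\ot V_\mu,
\qquad m\iota=1 .
\]
The image of $\iota$ is the {\bf Cartan component}. A {\bf word} is a tensor
product $w$ of simple objects, and $|w|$ is the sum of their highest weights.

When a node $i$ is fixed we write $\al=\al_i$, $\vp=\vp_i$ and $X=V_\vp$, and
we call $\nu$ a {\bf wall weight} if $\nu_i=0$. The {\bf head} of a word $w$ is
the sum of its isotypic components of types $|w|-n\al$, $n\ge0$. The head of
$w\ot w'$ lies in the tensor product of the heads. The head of $V_\la\ot V_\mu$
is the sum of the $V_{\la+\mu-n\al}$ with $0\le n\le\min(\la_i,\mu_i)$. Hence,
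for a wall weight $\nu$, tensoring with $V_\nu$ on either side does not change
the multiplicity spaces of a head, and
\[
\gamma=\iota m:V_\nu\ot V_\la\longrightarrow V_\la\ot V_\nu
\]
is an isomorphism on heads.

Let $e\in\End(X\ot X)$ be the projection onto $V_{2\vp-\al}$, and let $e_l$ be
$e$ acting on the factors $l,l+1$ of $X^{\ot n}$. The space
$H_n=\Hom(V_{n\vp-\al},X^{\ot n})$ has dimension $n-1$.

\begin{definition}
We put $\tau_i=\tr(e_1e_2|_{H_3})$. The same definition applies to a fusion
category with Grothendieck ring $R_k(LG)$ when $k$ is large.
\end{definition}

On $H_3$ the idempotents $e_1,e_2$ have rank one, so $e_1e_2e_1=\tau_ie_1$ and
$e_2e_1e_2=\tau_ie_2$. In $(\Rep U_q\g)^\xi$ one has
$\tau_i=(q^{d_i}+q^{-d_i})^{-2}$.

\begin{remark}\label{rem:wall}
Suppose $\la_i=\mu_i=\ka_i=1$. The multiplicity space of $V_{\la+\mu+\ka-\al}$
in $V_\la\ot V_\mu\ot V_\ka$ carries two analogous idempotents, and the trace
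of their product is again $\tau_i$. Indeed, the head of this word is that of
$(V_\nu\ot X)\ot(V_{\nu'}\ot X)\ot(X\ot V_{\nu''})$ for wall weights
$\nu,\nu',\nu''$, and $V_{\nu'}$ can be moved past the first $X$ by means of
$\gamma$.
\end{remark}

\subsection{Braided categories and unitary categories}

\begin{proposition}\label{prop:braided}
If $\cC$ admits a braiding, then it is non-degenerate.
\end{proposition}

\begin{proof}
The braiding acts on $H_3$ by $\sigma_l=x+(y-x)e_l$, $l=1,2$, with $xy\neq0$.
By naturality, $\sigma_1\sigma_2$ conjugates $e_1$ into $e_2$. The braid
relation reads
\[
(y-x)\bigl(xy+(y-x)^2\tau_i\bigr)(e_1-e_2)=0 .
\]
Suppose $\tau_i=0$. Then $e_1=e_2$, by conjugacy if $x=y$ and by the braid
relation otherwise. This gives $\tau_i=1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:unitary}
If $\cC$ is unitary, then $0<\tau_i\le\frac14$ for all $i$.
\end{proposition}

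\begin{proof}
Let $D_\la\ge1$ be the dimension of $V_\la$. On $V_\la\ot V_\mu\ot V_\nu$
consider the orthogonal projections $\Pi$ and $\Pi'$ onto the Cartan components
of the first two and of the last two factors. Let $t_\beta(\la,\mu,\nu)\ge0$ be
the trace of $\Pi\Pi'$ on the multiplicity space of $V_{\la+\mu+\nu-\beta}$.
The partial trace of $\Pi$ over $V_\la$ is the scalar $D_{\la+\mu}/D_\mu$.
Therefore
\begin{equation}\label{eq:trace}
\sum_\beta t_\beta(\la,\mu,\nu)\,D_{\la+\mu+\nu-\beta}
=\frac{D_{\la+\mu}D_{\mu+\nu}}{D_\mu}.
\end{equation}

Since $t_0=1$, the ratio $D_{\la+\mu}/D_\mu$ does not increase when a dominant
weight is added to $\mu$. It is at least $1/D_\la$, because $V_\mu$ occurs in
$V_\la^*\ot V_{\la+\mu}$. Its limit $g(\la)$, as all $\mu_j\to\infty$, extends
to a positive character $g$ of $P$. Decomposing $V_\la\ot V_\mu$ for large
$\mu$ shows that $D_\la$ is the Weyl character of $\la$ evaluated at $g$. After
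conjugating by the Weyl group $W$ we may assume $g(\al_j)\ge1$ for all $j$.

Let $R_g$ be the set of positive roots on which $g=1$, and $W_g$ the group
generated by their reflections. Up to a constant, the Weyl character formula
gives
\[
D_\la=\sum_{y\in W}\det(y)\,g\bigl(y(\la+\rho)\bigr)
\prod_{\beta\in R_g}\bigl(y(\la+\rho),\beta\bigr).
\]
Take $\la=\Lambda+\mu$ with $\Lambda=n(\rho-\vp)$ and $\mu_i\ge0$, and let
$n\to\infty$. The terms with $y\in W_g\{1,s_i\}$ dominate exponentially, and
$\al$ is the only positive root orthogonal to $\rho-\vp$. Whether or not
$\al\in R_g$, we obtain
\[
\frac{D_{\Lambda+\mu}}{D_\Lambda}\longrightarrow
L(\mu):=g(\mu)+g(\mu-\al)+\dots+g(s_i\mu)>0 .
\]

Apply \eqref{eq:trace} to $(\vp,\Lambda,2\vp)$. Here $t_0=t_\al=1$, since both
projections are the identity on the head. As
$L(\vp)L(2\vp)=L(3\vp)+L(3\vp-\al)$, positivity forces
$t_\beta(\vp,\Lambda,2\vp)\to0$ for the finitely many other $\beta$.

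In $X\ot V_\Lambda\ot X\ot X$, the Cartan projection of the first three factors
is dominated by that of the first two. Multiplying by the Cartan projection of
the last three and taking traces gives
\[
t_\beta(\vp,\Lambda+\vp,\vp)\le t_\beta(\vp,\Lambda,2\vp).
\]
By Remark \ref{rem:wall},
$t_\al(\vp,\Lambda+\vp,\vp)=\tr\bigl((1-e_1)(1-e_2)\bigr)=\tau_i$. So the limit
of \eqref{eq:trace} for $(\vp,\Lambda+\vp,\vp)$ is
\[
L(3\vp)+\tau_iL(3\vp-\al)=L(2\vp)^2/L(\vp).
\]
This gives $\tau_i=(2+g(\al)+g(\al)^{-1})^{-1}$.
\end{proof}

\subsection{The Cartan cocycle}

From now on $\cC$ is non-degenerate. The next proof adapts an argument on
invariant cocycles from \cite{NT}.

\begin{proposition}\label{prop:cocycle}
The maps $m$ can be chosen to be associative and unital.
\end{proposition}

\begin{proof}
On $V_\la\ot V_\mu\ot V_\ka$ we have $m(m\ot1)=\eta(\la,\mu,\ka)\,m(1\ot m)$
for a 3-cocycle $\eta$ on $P_+$. This free commutative monoid has the same
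cohomology as $P$. It therefore suffices to show that the antisymmetrization
$\Omega:\bigwedge^3P\to\KK^\times$ of $\eta$ is trivial.

Fix $i$ and a dominant wall weight $\nu$, and extend $\gamma$ additively to a
natural map $\gamma_Y:V_\nu\ot Y\to Y\ot V_\nu$. On heads we have
\[
(1\ot\gamma_{V_\mu})(\gamma_{V_\la}\ot1)
=\gamma_{V_\la\ot V_\mu}(1\ot\cE_{\la,\mu})
\]
for a unique automorphism $\cE_{\la,\mu}$ of the head of $V_\la\ot V_\mu$. Let
$\epsilon(\la,\mu)$ and $\epsilon'(\la,\mu)$ be its values on $V_{\la+\mu}$ and
$V_{\la+\mu-\al}$. Composing with $m(m\ot1)$ gives
\[
\epsilon(\la,\mu)=\frac{\eta(\nu,\la,\mu)\,\eta(\la,\mu,\nu)}{\eta(\la,\nu,\mu)},
\qquad\text{so}\qquad
\frac{\epsilon(\la,\mu)}{\epsilon(\mu,\la)}=\Omega(\nu,\la,\mu).
\]

Let $\la_i=1$. Moving $V_\nu$ past $V_\la^{\ot3}$ one factor at a time differs
from moving it at once by an automorphism $Z$ of the head. We can compute $Z$
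by grouping either the first two factors or the last two. On the multiplicity
space of $V_{3\la-\al}$ this yields
\[
e_1Z=\epsilon'(\la,\la)\,\epsilon(2\la-\al,\la)\,e_1,\qquad
Ze_2=\epsilon'(\la,\la)\,\epsilon(\la,2\la-\al)\,e_2 .
\]
By Remark \ref{rem:wall}, $e_1e_2\neq0$. Hence $\Omega(\nu,\al,\la)=1$.

Such $\la$ generate $P$, and $P$ is also generated by $\vp$ and the wall
weights. Thus $\Omega(\al_i,\cdot,\cdot)=1$ for all $i$, and $\Omega$ factors
through $\bigwedge^3(P/Q)$. This group is zero, since $P/Q$ has at most two
generators.
\end{proof}

\section{Modules over the Cartan algebra}

We fix associative maps $m$, making $A=\bigoplus_\la V_\la$ a graded algebra.
We write $\mu\le\la$ when $\la-\mu$ lies in the monoid $Q_+$ generated by the
simple roots. A weight is {\bf large} if all its coordinates are large.

\subsection{Regular modules}

By a {\bf module} we mean a family of objects $M_\la$, $\la\in\la^0+P_+$, with
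an associative unital action $a:M_\la\ot V_\mu\to M_{\la+\mu}$, such that each
$M_\la$ is a sum of objects $V_{\la+\ka}$ with $\ka$ in a fixed finite set.
Modules and their morphisms are regarded as germs: only large $\la$ matter.

Put $M_\la[\ka]=\Hom(V_{\la+\ka},M_\la)$. The transition maps
\[
M_\la[\ka]\longrightarrow M_{\la+\mu}[\ka],\qquad x\mapsto a(x\ot1)\iota,
\]
form a direct system, whose limit is the {\bf weight space} $M[\ka]$. This is
an exact functor of $M$. We call $M$ {\bf regular} if the transition maps are
bijective for large $\la$. Regular modules form an abelian category $\cM$.

The basic examples are $\cO(\ka)_\la=V_{\la+\ka}$ and $\cO=\cO(0)$. If
$I\subset P$ is a lower set for $\le$, the components $V_{\la+\ka}$ with
$\ka\in I$ form a submodule $M_I$. A regular module with a single weight $\ka$
is $M[\ka]\ot\cO(\ka)$. So the objects of $\cM$ have finite length, and the
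$\cO(\ka)$ are its simple objects.

The shifts $(S^\mu M)_\la=M_{\la+\mu}$ commute with the left action
$(V\ot M)_\la=V\ot M_\la$ of $\cC$. For a word $w$, multiplication gives a
surjection
\[
\pi:w\ot\cO(\ka)\longrightarrow\cO(|w|+\ka).
\]
The {\bf top vector} of $w\ot\cO(\ka)$ is the vector of weight $|w|+\ka$ which
$\pi$ sends to the canonical generator. We write $v_\la$ for the top vector of
$V_\la\ot\cO$, and $\wp$ for Kostant's partition function.

\begin{lemma}\label{lem:regular}
The module $V_\nu\ot\cO$ is regular, and its weight multiplicities are those of
the $G$-module of highest weight $\nu$. Hence $\cC$ acts on $\cM$.
\end{lemma}

\begin{proof}
For large $\la$ the dimension of $(V_\nu\ot\cO)_\la[\nu-\beta]$ is the
classical weight multiplicity. Let $\delta_\beta(\nu)$ be the amount by which
this exceeds the dimension of the direct limit. Then
$0\le\delta_\beta(\nu)\le\wp(\beta)$, and we must show that
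$\delta_\beta=0$.

Clearly $\delta_0=0$. Assume $\delta_{\beta'}=0$ for all $\beta'<\beta$, and
consider the weight $\nu+\mu-\beta$ in $V_\nu\ot V_\mu\ot\cO$. Decomposing
$V_\nu\ot V_\mu$ shows that its multiplicity falls short of the classical value
by $\delta_\beta(\nu+\mu)$.

We can instead filter $V_\mu\ot\cO$ by lower sets. The layers of weight
$\mu-\beta'$ with $\beta'<\beta$ are sums of the classical number of copies of
$\cO(\mu-\beta')$, and they contribute a shortfall $\delta_\beta(\nu)$. The
layer $N$ of weight $\mu-\beta$ satisfies
$(V_\nu\ot N)[\nu+\mu-\beta]\cong N[\mu-\beta]$ by associativity of $m$, and it
contributes $\delta_\beta(\mu)$. The other layers do not contribute to this
weight. So $\delta_\beta$ is additive and bounded, hence zero.
\end{proof}

Let $U_\beta$ be the space of natural maps $M[0]\to M[-\beta]$ on $\cM$. By
shifting, it acts as $M[\ka]\to M[\ka-\beta]$ for every $\ka$, and
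$U=\bigoplus U_\beta$ is a graded algebra.

\begin{proposition}\label{prop:U}
For large $\la$ the map $u\mapsto uv_\la$ is injective on $U_\beta$. In
particular $U_0=\KK$ and $\dim U_\beta\le\wp(\beta)$. The weight spaces identify
$\cM$ with the category of finite-dimensional $P$-graded $U$-modules.
\end{proposition}

\begin{proof}
An element $x\in M_\la[0]$ defines a morphism $V_\la\ot\cO(-\la)\to M$ which
sends the top vector to $x$. So the kernels of the maps $u\mapsto uv_\la$
decrease as $\la$ grows, and have zero intersection. Their codimension is at
most $\wp(\beta)$, so they are eventually zero.

The sum of the weight spaces is an exact faithful functor. It identifies $\cM$
with the finite-dimensional comodules over the coalgebra dual to its
endomorphism algebra \cite[Section 1.10]{EGNO}. As the $U_\beta$ are
finite-dimensional, these are the finite-dimensional graded $U$-modules.
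\end{proof}

The proof also shows that every object of $\cM$ is a quotient of a sum of
modules $V_\la\ot\cO(\ka)$.

\subsection{The first lowering operator}

Fix $i$. The space $Y_n=(X^{\ot n}\ot\cO)[n\vp-\al]$ has dimension $n$. It is
the sum of $H_n$ and of the {\bf Cartan line} $(V_{n\vp}\ot\cO)[n\vp-\al]$.
Each $e_l$ kills the Cartan line and has image in $H_n$.

Applying $\pi$ to the last $n-l$ factors gives a surjection $Y_n\to Y_l$. Its
kernels form a complete flag $Y_n=Y_n^0\supset Y_n^1\supset\dots\supset Y_n^n=0$.
If $\ka$ is a maximal weight of $N\in\cM$, then
$(w\ot N)[|w|+\ka]=N[\ka]$, and this space lies in the Cartan component of $w$.
Applying this to the kernels of $\pi$, we see that $e_l$ kills $Y_n^{l+1}$, has
image in $Y_n^{l-1}$, and acts on $Y_n^{l-1}/Y_n^{l+1}\cong Y_2$ as $e$. The
last isomorphism respects the flags.

\begin{lemma}\label{lem:flag}
The image of $e_l$ on $Y_n$ is a line not contained in $Y_n^l$, and these lines
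span $H_n$. The Cartan line is not contained in $Y_n^1$.
\end{lemma}

\begin{proof}
If $e$ preserved $Y_2^1$, then $e_1$ and $e_2$ would be triangular on $Y_3$,
with their non-zero diagonal entries in different places. This would give
$\tau_i=0$. So $Y_2^1$ is neither the image nor the kernel of $e$.

The statement on images follows. Also $e_ly\ne0$ whenever
$y\in Y_n^l\setminus Y_n^{l+1}$ with $1\le l<n$, so no such $y$ lies in the
Cartan line.
\end{proof}

\begin{lemma}\label{lem:nonsplit}
The space $U_{\al_i}$ is spanned by one element $F_i$, and $F_iv_\vp\ne0$.
\end{lemma}

\begin{proof}
We know that $\dim U_\al\le1$. If $U_\al v_\vp=0$, there is a non-zero morphism
$X\ot\cO\to\cO(\vp-\al)$. Choose a large degree $\la=(n-1)\vp+\nu$, with $\nu$ a
wall weight, in which it is defined.

The map $\iota:V_{\la+\vp}\to X\ot V_\la$ generates a morphism
$V_{\la+\vp}\ot\cO(-\la)\to X\ot\cO$. It factors through
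$V_{n\vp}\ot\cO(\nu-\la)$. In weight $\vp-\al$ the first factor is bijective,
since $\nu$ is a wall weight, and the second is the map from the Cartan line of
$Y_n$ to $Y_1$. By Lemma \ref{lem:flag}, the composite to $\cO(\vp-\al)$ is
therefore non-zero. But it is generated by a map
$V_{\la+\vp}\to V_{\la+\vp-\al}$, which must vanish.
\end{proof}

\subsection{A three-term recurrence}

For $c\in\KK$ let $M(\ka,c)$ be the $U$-module with basis $g_0,g_1$ of weights
$\ka,\ka-\al$ and $F_ig_0=cg_1$. It is an extension of $\cO(\ka)$ by
$\cO(\ka-\al)$. A {\bf lift} is a morphism
\[
w\ot M(\ka,c)\longrightarrow M(\ka+|w|,c')
\]
which induces $\pi$ on the submodule and on the quotient. In the weight space
$\ka+|w|-\al$ of the source, let $f$ be the top vector of $w\ot\cO(\ka-\al)$,
and let $t$ be the image under $F_i$ of the top vector of the source. A lift is
the same thing as a linear form $\phi$ on this weight space with $\phi(f)=1$ and
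$\phi(t)=c'$.

Suppose $|w|_i=1$. By Lemma \ref{lem:nonsplit}, applied to the quotient
$X\ot\cO(\nu)$ of $X\ot V_\nu\ot\cO$, we have $F_iv_{\vp+\nu}\neq0$ for all
dominant wall weights $\nu$. Hence $f,t$ is a basis, and there is a unique lift
for every $c'$.

Suppose $|w|=\nu$ is a wall weight. Then $t=s(\nu)cf$ for a multiplicative
function $s$. There is a lift exactly when $c'=s(\nu)c$, and it is unique. We
have $s(\nu)\ne0$, because $M(\vp,1)$ is a quotient of $X\ot\cO$ and
$F_iv_{\vp+\nu}\neq0$.

Now consider the composite of two lifts
\[
\Phi:X\ot X\ot M(\ka,c_0)\to X\ot M(\ka+\vp,c_1)\to M(\ka+2\vp,c_2).
\]
Its restriction to $V_{2\vp-\al}\ot M(\ka,c_0)$ is given by one scalar, which
is independent of $\ka$. The construction works equally well when the $c_l$ are
vectors in a space $E$ and the submodules are tensored with $E$. So this scalar
is a linear form $a_0c_0+a_1c_1+a_2c_2$.

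\begin{proposition}\label{prop:recurrence}
We have $a_0a_2\neq0$. The ratio $p_i$ of the roots of $a_0+a_1z+a_2z^2$ is
either $1$ or not a root of unity.
\end{proposition}

\begin{proof}
Take $\ka=\vp$ and $c_0=1$, so that $\Phi$ is a linear form on $Y_3$. Here $f$
spans $Y_3^2$ and $t$ spans the Cartan line. Let $t'\in Y_3^1\cong Y_2$ be the
vector $t$ of $Y_2$. Then $f,t',t$ is a basis on which $\Phi$ takes the values
$1,c_1,c_2$. So the image of $e_1$ is spanned by $a_0f+a_1t'+a_2t$. It is not
contained in $Y_3^1$, whence $a_2\ne0$. Since $e_2$ kills $t$ and $t'$, and
$e_2e_1\neq0$, we get $a_0\ne0$.

Let $(c_n)$ solve $a_0c_n+a_1c_{n+1}+a_2c_{n+2}=0$ with $c_0=0$ and $c_1=1$.
Compose the corresponding lifts and restrict to the summand $\cO$ of $M(0,0)$.
This gives a surjection $X^{\ot n}\ot\cO\to M(n\vp,c_n)$ which kills the image
of each $e_l$. The resulting non-zero form on $Y_n$ kills $H_n$ by Lemma
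\ref{lem:flag}, so it does not kill the Cartan line. That line is spanned by
$t$, since $t$ maps to $F_iv_\vp\ne0$ in $Y_1$. Thus $c_n\ne0$ for all $n\ge1$.
If $p_i\neq1$, this says that $p_i^n\ne1$.
\end{proof}

Let $\cS_i$ be the two-dimensional space of functions $c:P\to\KK$ such that
\[
c(\ka+\nu)=s(\nu)c(\ka),\qquad a_0c(\ka)+a_1c(\ka+\vp)+a_2c(\ka+2\vp)=0
\]
for all $\ka$ and all dominant wall weights $\nu$. It contains characters
$\chi_i,\chi_i'$ of $P$ with $\chi_i(\ka)=p_i^{\ka_i}\chi_i'(\ka)$. They form a
basis if $p_i\ne1$. If $p_i=1$, a basis is $\chi_i(\ka)$, $\ka_i\chi_i(\ka)$.

\begin{proposition}\label{prop:left}
Let $c\in\cS_i$ and $N^\ka=M(\ka,c(\ka))$. There are lifts
$\phi_\la:V_\la\ot N^\ka\to N^{\ka+\la}$ with
$\phi_\la(1\ot\phi_\mu)=\phi_{\la+\mu}(m\ot1)$.
\end{proposition}

\begin{proof}
There is a unique lift for each fundamental weight. For a word $w$ in the
fundamental objects, let $\phi_w$ be their composite. We must show that
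$\phi_w=\phi_{|w|}(m\ot1)$, where $\phi_{|w|}$ depends only on $|w|$.

If $j\ne j'$, the product $V_{\vp_j}\ot V_{\vp_{j'}}$ does not contain
$V_{\vp_j+\vp_{j'}-\al}$. The composite of the two lifts, in either order,
therefore factors through the unique lift for $V_{\vp_j+\vp_{j'}}$. This lets
us reorder the letters, so we may take $w=w'\ot X^{\ot n}$, with $|w'|$ a wall
weight and the letters of $w'$ in a fixed order.

By the recurrence and Lemma \ref{lem:flag}, $\phi_w$ kills the isotypic
component of type $|w|-\al$. The remaining components, other than the Cartan
component, have no weight in common with the target.
\end{proof}

\section{Reconstruction of the quantum group}

\subsection{Functors commuting with fusion}

Let $\cT$ be the category of $\cC$-module functors $T:\cM\to\cM$ which have a
finite filtration whose quotients are shifts. Such functors are exact, and
$\cT$ is closed under composition. A morphism in $\cT$ is determined by its
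values on the $\cO(\ka)$, and these commute with $\pi$. Hence
$\Hom(S^\mu,S^\nu)$ is $\KK$ if $\mu=\nu$ and zero otherwise. It follows that
$\cT$ is abelian, with the shifts as its simple objects.

\begin{lemma}\label{lem:Tc}
For each $c\in\cS_i$ there is an extension $0\to S^{-\al_i}\to T_c\to S^0\to0$
in $\cT$ with $T_c\,\cO(\ka)=M(\ka,c(\ka))$.
\end{lemma}

\begin{proof}
Given $M\in\cM$ and a left $A$-module $(N^\ka)$ in $\cM$, form the bar complex
of graded $U$-modules
\[
B_n(M,N)=\bigoplus M_\la\ot V_{\mu^1}\ot\dots\ot V_{\mu^n}\ot
N^{-\la-\mu^1-\dots-\mu^n}.
\]
For $N^\ka=\cO(\ka)$ it is a resolution of $M$, since its weight spaces are
direct limits of multiplicity spaces of the usual bar resolution.

For $N$ as in Proposition \ref{prop:left}, the long exact sequence now shows
that $T_cM=H_0B(M,N)$ is an extension of $M$ by $S^{-\al_i}M$. By the five
lemma it depends only on the germ of $M$. It commutes with the left action of
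$\cC$. Finally $T_c\,\cO(\ka)=N^\ka$, because $\cO(\ka)$ is a free module.
\end{proof}

\begin{lemma}\label{lem:split}
Let $T\in\cT$ be an extension of $S^0$ by $S^{-\beta}$ which splits on every
$\cO(\ka)$. Suppose that $\beta=0$, or that
$\Hom(V_\la\ot\cO,\cO(\la-\beta))=0$ for all $\la$. Then $T$ splits.
\end{lemma}

\begin{proof}
Choose sections $\cO(\ka)\to T\cO(\ka)$. Their failure to commute with $\pi$ is
a family of morphisms $V_\la\ot\cO(\ka)\to\cO(\ka+\la-\beta)$. In the second
case these vanish.

If $\beta=0$, they are scalars forming an additive cocycle on $P$, partially
ordered by $P_+$. This ordered set is directed, so the cocycle is a coboundary
and can be removed by changing the sections.

Sections commuting with $\pi$ define a map $B_0(M,\cO(\cdot))\to TM$ which
kills the boundaries. This is a splitting of $T$ as a module functor.
\end{proof}

By Proposition \ref{prop:U} and Lemma \ref{lem:split},
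$\Ext^1_\cT(S^\mu,S^\nu)=0$ unless $\nu<\mu$. So each $T\in\cT$ has canonical
subfunctors $T_I$, indexed by lower sets, with layers $T[\mu]\ot S^\mu$ for
certain vector spaces $T[\mu]$. The weight space of $T_{\le\mu}M_{\le\ka}$ of
weight $\mu+\ka$ is $T[\mu]\ot M[\ka]$. These subspaces split the filtration
induced by $T$, and give a natural decomposition
\begin{equation}\label{eq:decomp}
(TM)[\nu]=\bigoplus_{\mu+\ka=\nu}T[\mu]\ot M[\ka].
\end{equation}
In the same way $(TT')[\nu]=\bigoplus T[\mu]\ot T'[\nu-\mu]$. These
decompositions are associative, as is seen from the submodules
$T_{\le\mu}T'_{\le\mu'}M_{\le\ka}$.

Let $F_j^T(\ka):T[\mu]\to T[\mu-\al_j]$ be the action of $F_j$ on $T\cO(\ka)$.
For $g\in T[\mu]$ and $x\in M[\ka]$ we have
\begin{equation}\label{eq:leibniz}
F_j(g\ot x)=F_j^T(\ka)g\ot x+g\ot F_jx .
\end{equation}
Indeed, the left side lies in $T_{\le\mu}M_{\le\ka}$, so it has only these two
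components. They are computed in the quotients $T_{\le\mu}(M[\ka]\ot\cO(\ka))$
and $T[\mu]\ot S^\mu M_{\le\ka}$.

\subsection{The quantum group relations}

We draw two consequences from \eqref{eq:leibniz} with $T=T_c$, $c\in\cS_i$.

First, let $u$ be a homogeneous polynomial in the $F_j$. Define
$\partial_{c,\ka}u$ by deleting one letter $F_i$ in all possible ways, each time
multiplying by $c(\ka-\beta)$, where $\beta$ is the degree of the letters to its
right. For $x\in M[\ka]$ we have in $T_cM$
\begin{equation}\label{eq:deriv}
u(g_0\ot x)=g_0\ot ux+g_1\ot(\partial_{c,\ka}u)x .
\end{equation}
So if $u=0$ in $U$, then $\partial_{c,\ka}u=0$ in $U$.

Second, choose $0\neq c_i\in\cS_i$ with $c_i(0)=0$. Then $T_{c_i}\cO$ splits,
and hence so does $T_{c_i}(V\ot\cO)=V\ot T_{c_i}\cO$ for every $V\in\cC$. Write
a section as $x\mapsto g_0\ot x+g_1\ot E_ix$. The operator $E_i$ on $V\ot\cO$
raises weights by $\al_i$, and
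\begin{equation}\label{eq:EF}
E_iF_j-F_jE_i=\delta_{ij}\,c_i(\ka)\qquad\text{in weight }\ka .
\end{equation}

\begin{lemma}\label{lem:parameters}
After interchanging $\chi_i$ and $\chi_i'$ for some $i$, we have
\begin{equation}\label{eq:chi}
\chi_j(\al_i)\,\chi_i'(\al_j)=1\qquad\text{for all }i,j .
\end{equation}
Moreover $\chi_i(\al_i)=p_i=p^{d_i}$ for some $p\in\KK^\times$.
\end{lemma}

\begin{proof}
The trace of \eqref{eq:EF} on the weights $\vp_i$ and $\vp_i-\al_i$ of
$V_{\vp_i}\ot\cO$ gives $c_i(\vp_i)+c_i(\vp_i-\al_i)=0$. This says that
$\chi_i'(\al_i)=p_i^{-1}$, so $\chi_i(\al_i)=p_i$. Since $p_i\ne-1$, applying
$\partial_{\chi_i,\ka}$ shows that $F_i^2\neq0$.

Suppose $(\al_i,\al_j)=0$. As $\wp(\al_i+\al_j)=1$, there is a non-trivial
relation $r_0F_iF_j+r_1F_jF_i=0$. Differentiating it with $\chi_j$ and with
$\chi_i'$ gives $r_0+r_1\chi_j(\al_i)^{-1}=0$ and
$r_0\chi_i'(\al_j)^{-1}+r_1=0$, which imply \eqref{eq:chi}.

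Suppose $i,j$ are adjacent, named so that $\langle\al_j,\al_i^\vee\rangle=-1$.
By Proposition \ref{prop:recurrence}, translation by $-\al_i$ is not a scalar
on $\cS_j$. Differentiating with all $c\in\cS_j$ therefore shows that $F_iF_j$
and $F_jF_i$ are linearly independent. As $\wp(2\al_i+\al_j)=2$, there is a
non-trivial relation
\[
r_0F_i^2F_j+r_1F_iF_jF_i+r_2F_jF_i^2=0 .
\]
Differentiating it with $c\in\cS_j$ shows that $r_0+r_1z+r_2z^2$ annihilates
the translation. So this polynomial has degree two, with roots
$\chi_j(\al_i)^{-1}$ and $\chi_j'(\al_i)^{-1}$. Now differentiate with $\chi_i$,
and put $x=\chi_i(\al_j)^{-1}$. We get
\[
r_0x(1+p_i^{-1})+r_1=0,\qquad r_1xp_i^{-1}+r_2(1+p_i^{-1})=0 .
\]
So the roots are also $\chi_i(\al_j)$ and $p_i\chi_i(\al_j)=\chi_i'(\al_j)$.

The Dynkin diagram is a tree. We can therefore name the characters, node by
node, so that \eqref{eq:chi} holds along every edge in both directions. It
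follows that
$p_i^{\langle\al_j,\al_i^\vee\rangle}=p_j^{\langle\al_i,\al_j^\vee\rangle}$.
Hence $p_i=p^{d_i}$, where $p$ is the value at a short simple root.
\end{proof}

Choose $q$ with $q^2=p$, taking $q=1$ if $p=1$, and put $q_i=q^{d_i}$. Define a
bicharacter $\sigma$ on $Q\times P$ by
\[
\chi_i(\ka)=\sigma(\al_i,\ka)\,q_i^{\ka_i},\qquad
\chi_i'(\ka)=\sigma(\al_i,\ka)\,q_i^{-\ka_i}.
\]
We normalize $c_i(\ka)=\sigma(\al_i,\ka)[\ka_i]_{q_i}$, with the usual quantum
integers. By Lemma \ref{lem:parameters}, $\sigma$ is alternating on $Q$. So
there is a bicharacter $b$ on $Q\times P$ with
$\sigma(\beta,\beta')=b(\beta,\beta')/b(\beta',\beta)$ for $\beta,\beta'\in Q$.

\begin{proposition}\label{prop:simple}
The operators given in weight $\ka$ by
\[
\bar F_i=b(\al_i,\ka)^{-1}F_i,\qquad
\bar E_i=b(\al_i,\ka+\al_i)\,\sigma(\al_i,\ka)^{-1}E_i
\]
make $V_\la\ot\cO$ the simple $U_q\g$-module of highest weight $\la$. The
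algebra $U$ is generated by the $F_i$.
\end{proposition}

\begin{proof}
Relation \eqref{eq:EF} becomes $[\bar E_i,\bar F_j]=\delta_{ij}[\ka_i]_{q_i}$.
The subspace generated from $v_\la$ by the $\bar F_i$ is a highest weight
module for these relations. Its unique simple graded quotient is the simple
$U_q\g$-module of highest weight $\la$, which has the classical dimension
because $q=1$ or $q$ is not a root of unity. By Lemma \ref{lem:regular}, both
the subspace and its quotient are all of $V_\la\ot\cO$. The last statement now
follows from Proposition \ref{prop:U}.
\end{proof}

\subsection{The tensor product}

Let $\cT'\subset\cT$ be the full subcategory of those $T$ for which
\[
F_j^T(\ka)=\chi_j(\ka)F_j^T(0)\qquad\text{for all }j,\ka .
\]
It contains the shifts and is closed under sums and subquotients. By
\eqref{eq:leibniz} it is closed under composition.

\begin{proposition}\label{prop:equiv}
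The functor $\cT'\to\cM$, $T\mapsto T\cO$, is an equivalence.
\end{proposition}

\begin{proof}
The functor is exact and is a bijection on simple objects. Let $T\in\cT'$ be an
extension of $S^0$ by $S^{-\beta}$ such that $T\cO$ splits. Then every
$T\cO(\ka)$ splits. This holds by the definition of $\cT'$ if $\beta$ is a
simple root, and otherwise because the $F_j$ generate $U$. Since $v_\la$
generates $V_\la\ot\cO$, Lemma \ref{lem:split} shows that $T$ splits.

So the functor is injective on $\Ext^1$ between simple objects. By induction on
length, it preserves socles and is bijective on subobjects. Applying this to
graphs of morphisms shows that it is fully faithful. Its essential image $\cM'$
is closed under sums, subquotients and shifts, and therefore consists of the
modules killed by a graded ideal $I\subset U$.

We claim that $\cM'$ is stable under $T_{c_i}$. Let $T\in\cT'$. By
\eqref{eq:chi}, multiplication by $\chi_i'(\mu)$ on $T[\mu]$ is an isomorphism
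of $U$-modules $TS^{-\al_i}\cO\to S^{-\al_i}T\cO$. By fullness it comes from an
isomorphism $TS^{-\al_i}\cong S^{-\al_i}T$. We use it to regard both $T_{c_i}T$
and $TT_{c_i}$ as extensions of $T$ by $S^{-\al_i}T$. Let $T''$ be their Baer
difference.

By \eqref{eq:leibniz}, $F_j^{T''}(\ka)$ has diagonal blocks $F_j^T(\ka)$. Its
off-diagonal block vanishes unless $j=i$, in which case it acts on $T[\mu]$ by
\[
c_i(\ka+\mu)-\chi_i'(\mu)\,c_i(\ka)=\chi_i(\ka)\,c_i(\mu).
\]
Hence $T''\in\cT'$. As $T_{c_i}\cO$ splits, so does $TT_{c_i}\cO$. Thus
$T''\cO\cong T_{c_i}(T\cO)$, which proves the claim.

Suppose $I\ne0$, and let $u\in I$ be a non-zero homogeneous element of minimal
degree. This degree is not zero, since $\cO\in\cM'$. By the claim and
\eqref{eq:deriv}, every $\partial_{c_i,\ka}u$ lies in $I$, and so vanishes. By
\eqref{eq:EF},
\[
E_iuv_\la=(\partial_{c_i,\la}u)v_\la=0\qquad\text{for all }i,\la .
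\]
Proposition \ref{prop:simple} gives $uv_\la=0$ for all $\la$, contrary to
Proposition \ref{prop:U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The second statement was proved in Propositions \ref{prop:braided} and
\ref{prop:unitary}. For the first, let $L(V)$ be the graded vector space of
$V\ot\cO$. By Proposition \ref{prop:simple}, $L$ is a linear equivalence
$\cC\to\Rep U_q\g$.

By Proposition \ref{prop:equiv}, there is $T_V\in\cT'$, functorial in $V$, with
$T_V\cO\cong V\ot\cO$. We have
\[
V\ot V'\ot\cO\cong V\ot T_{V'}\cO\cong T_{V'}(V\ot\cO).
\]
So \eqref{eq:decomp} gives a natural isomorphism
$L(V)\ot L(V')\cong L(V\ot V')$. It is associative, because the displayed
isomorphism comes from an isomorphism $T_{V\ot V'}\cong T_{V'}T_V$ of module
functors, and \eqref{eq:decomp} is associative. For $x,y$ of weights $\ka,\mu$,
formula \eqref{eq:leibniz} reads
\[
F_i(x\ot y)=F_ix\ot y+\chi_i(\ka)\,x\ot F_iy .
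\]

Choose $J:P\times P\to\KK^\times$ such that, for $\beta\in Q$,
\[
J(\ka+\beta,\mu)=b(\beta,\mu)\,J(\ka,\mu),\qquad
J(\ka,\mu+\beta)=\frac{b(\beta,\ka)}{\sigma(\beta,\ka)}\,J(\ka,\mu).
\]
The two rules are compatible by the choice of $b$. Multiply our isomorphism by
$J(\ka,\mu)$. It then intertwines $\bar F_i$ with the standard coproduct
$\bar F_i\ot1+q_i^{\ka_i}\ot\bar F_i$. A graded map between finite-dimensional
modules which commutes with all $\bar F_i$ is $U_q\g$-linear.

The new isomorphism is associative up to the coboundary of $J$. By the two
rules, this coboundary is invariant under $Q$ in each variable, so it is a
3-cocycle on $P/Q$. Hence $L$ is a monoidal equivalence onto a twist of
$\Rep U_q\g$.
\end{proof}

\begin{remark}\label{rem:choice}
We were free to interchange $\chi_i$ and $\chi_i'$ for all $i$ at once, and to
choose the square root of $p$. So if $p\neq1$, the theorem holds for each $q$
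with $q^2=p^{\pm1}$, with $\xi$ depending on the choice.
\end{remark}

\begin{corollary}\label{cor:cqg}
The representation category of a compact quantum group with the fusion rules of
$G$ is equivalent to $(\Rep U_q\g)^\xi$ for some $q>0$ and some $\xi$.
\end{corollary}

\begin{proof}
For a short simple root, $\tau_i=(2+p+p^{-1})^{-1}$ lies in $(0,\frac14]$ by
Proposition \ref{prop:unitary}. Hence $p>0$.
\end{proof}

\section{A finite presentation of tilting modules}

We now show that a monoidal functor on tilting modules can be specified by a
bounded amount of data. Explicit presentations by webs are known for particular
groups \cite{Kup,CKM}. The argument below is in the spirit of the cellular
bases of \cite{Eli,AST}.

Let $U_q\g$ be Lusztig's form of the quantum group at $q\in\CC^\times$, with
Weyl modules $\Delta_\la$. The {\bf height} of $\la$ is
$\langle\la,2\rho^\vee\rangle$. Let $N$ be the height of $3\rho$. We assume
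that $q=1$, or that $q^2$ has infinite or sufficiently large order. Then the
Weyl modules of height at most $N$ are simple and tilting.

In this section the {\bf letters} are the modules $\Delta_{\rho_J}$, where $J$
is a non-empty set of nodes and $\rho_J=\sum_{j\in J}\vp_j$. Let $\cW_q$ be the
strict monoidal category of words in these letters, with all $U_q\g$-linear
maps as morphisms. Its additive idempotent completion is the category of
tilting modules. Let $\cW_q^{\le N}$ be the full subcategory of words of height
at most $N$, with its partially defined tensor product.

A word $J_1\cdots J_n$ is {\bf standard} if $J_1\supset\dots\supset J_n$. Every
dominant weight is the weight of exactly one standard word. Order the letters
totally, so that a set precedes its proper subsets. Order the words by height,
then by length, then lexicographically. This is a well-order compatible with
concatenation.

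Replacing a non-standard pair $JJ'$ by $(J\cup J')(J\cap J')$, with an empty
set omitted, lowers a word. So the standard word is the least word of its
weight.

For a two-letter word $x$, let $R\subset x$ be the Cartan component if $x$ is
standard, and zero otherwise. The complement of $R$ is a summand of a sum of
lower words. We can therefore write the projection onto it as $\sum ud$, where
each $d$ maps $x$ to a lower word and $u$ maps back. These maps, tensored with
identities, are the {\bf down} and {\bf up} maps.

For a word $w$, let $R_l\subset w$ be the submodule with $R$ in positions
$l,l+1$, and put
\[
w_l=w/R_l,\qquad w_{ll'}=w/(R_l+R_{l'}).
\]
Both are summands of sums of words lower than $w$.

\begin{lemma}\label{lem:cech}
Let $w\ge w'$ be words. The sequence
\[
\bigoplus_{l<l'}\Hom(w_{ll'},w')\longrightarrow\bigoplus_l\Hom(w_l,w')
\longrightarrow\Hom(w,w')
\]
is exact. The last map is onto unless $w=w'$ is standard, in which case its
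cokernel is spanned by the identity.
\end{lemma}

\begin{proof}
We use Lusztig's based modules \cite[Chapter 27]{Lus}. Tensor products of based
modules are based, in an associative way. The Cartan component of a product of
two simple modules is spanned by part of the basis, and this property of a
submodule is preserved by tensoring with a based module. The integral form of a
based module has a Weyl filtration.

It follows that each $R_l$ is spanned by a subset of one basis of $w$, the same
subset for all $q$. Examining one basis element at a time, we see that the
complex
\[
0\to\bigcap_lR_l\to w\to\bigoplus_lw_l\to\bigoplus_{l<l'}w_{ll'}\to\cdots
\]
is exact. It is bounded and its terms have Weyl filtrations. Since $w'$ is
tilting, it stays exact under $\Hom(\cdot,w')$.

If $w$ is not standard, then $\bigcap R_l=0$. If $w$ is standard, we claim that
$\bigcap R_l=\Delta_{|w|}$. It is enough to check this at $q=1$. Embed each
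letter in a product of fundamental modules. By Kostant's argument with the
Casimir operator, a vector lies in the Cartan component of a product exactly
when it lies in the Cartan component of every pair of factors.

For a vector of $\bigcap R_l$, this holds for pairs in the same letter or in
adjacent letters. In particular the vector is symmetric in equal fundamental
factors of adjacent letters. As the word is standard, these symmetries move the
later factor of any pair into a letter adjacent to that of the earlier one.
This proves the claim.

Finally, for standard $w\ge w'$, the space $\Hom(\Delta_{|w|},w')$ vanishes
unless $w'=w$, and then it is spanned by the inclusion.
\end{proof}

The contravariant duality of $U_q\g$-modules fixes the letters and preserves
tensor products. So there is a dual statement for $w\le w'$.

\begin{proposition}\label{prop:presentation}
Every linear functor from $\cW_q^{\le N}$ to a strict linear monoidal category,
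which preserves the unit and the tensor products that are defined, extends to a
monoidal functor on $\cW_q$.
\end{proposition}

\begin{proof}
Let $\cF$ be the linear monoidal category presented by the morphisms and
relations of $\cW_q^{\le N}$. We show that the canonical functor
$\Psi:\cF\to\cW_q$ is fully faithful.

By Lemma \ref{lem:cech}, its dual, and induction on the pair $\{w,w'\}$, every
morphism $w\to w'$ in $\cW_q$ is a linear combination of composites of up and
down maps which pass only through words $\le\max(w,w')$. So $\Psi$ is full. For
words of height at most $N$ these expressions hold in $\cF$ too. In particular
the up and down maps generate $\cF$.

Consider in $\cF$ an up map into a word $y$ followed by a down map. If they
involve disjoint letters of $y$, they can be interchanged. Otherwise they
involve at most three letters, and their composite is a morphism between two
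words lower than this subword, tensored with identities. In both cases the
composite can be rewritten using only words lower than $y$.

By induction on the highest word visited, every morphism $w\to w'$ in $\cF$ is
a combination of composites through words $\le\max(w,w')$. If $w\ge w'$, such a
composite is the identity or starts with a down map.

We prove faithfulness by induction on $\{w,w'\}$; by duality we may assume
$w\ge w'$. The objects $w_l,w_{ll'}$ and the commuting projections
$w\to w_l\to w_{ll'}$ exist in the idempotent completion of $\cF$, since they
are built from subwords of at most three letters.

Let $\Psi(f)=0$. By the above, $f$ is a sum of maps $w\to w_l\to w'$, plus a
multiple of the identity if $w=w'$ is standard. This multiple is zero, as is
seen on the highest weight vector. By induction, $\Psi$ is bijective on
$\Hom(w_l,w')$ and on $\Hom(w_{ll'},w')$. The exactness in Lemma
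\ref{lem:cech} now gives $f=0$.
\end{proof}

\section{The case of finite level}

We recall two standard facts \cite{AP,Saw}. Let $\theta$ be the highest root.

First, the quotient map $R(G)\to R_k(LG)$ sends the Weyl character of $\la$ to
zero if $(\la+\rho,\beta)\in\ell_k\ZZ$ for some root $\beta$. Otherwise it
sends it to plus or minus a basis element.

Second, let $q^2$ have large finite order $\ell$. Put $\theta_q=\theta$ if
$n_G$ divides $\ell$, and let $\theta_q$ be the highest short root otherwise.
The {\bf alcove} of $q$ consists of the dominant $\la$ with
$(\la+\rho,\theta_q)<\ell$. An indecomposable tilting module has non-zero
quantum dimension exactly when its highest weight lies in the alcove. On the
closed alcove, $\Delta_\la$ is simple and tilting. If $\ell=\ell_k$, the
indecomposable tilting modules outside the alcove have class zero in
$R_k(LG)$. If $q=1$ or $q$ is not a root of unity, we take the alcove to be
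$P_+$.

\begin{theorem}\label{thm:finite}
For all sufficiently large $k$, every non-degenerate fusion category $\cC$ with
Grothendieck ring $R_k(LG)$ has the following property. There is a root of
unity $p$ of order $\ell_k$ such that, for each $q$ with $q^2=p^{\pm1}$, $\cC$
is equivalent to a twist of $\cC(\g,q)$.
\end{theorem}

\begin{proof}
Suppose there are counterexamples $\cC_k$ for infinitely many $k$, and fix a
non-principal ultrafilter on these levels. The ultrapower $\KK$ of $\CC$ is
algebraically closed of characteristic zero.

For fixed $\la,\mu$ and large $k$, fusion agrees with the tensor product of
$G$-modules. So the ultraproducts of the morphism spaces between fixed sums of
objects $V_\la$ form a non-degenerate category of type $G$ over $\KK$. By
Theorem \ref{thm:generic} it is equivalent to $(\Rep U_q\g)^\xi$ for some
$q=(q_k)$. As $P/Q$ is finite, we may take $\xi$ with values in the roots of
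unity of $\CC$. Twisting all $\cC_k$, we may assume $\xi=1$.

Along the ultrafilter, either $q_k=1$ or the order of $q_k^2$ tends to infinity
(it may be infinite). The restriction of the equivalence to words of height at
most $N$ is a solution of finitely many polynomial equations. For almost all
$k$ it therefore gives a functor $\cW_{q_k}^{\le N}\to\cC_k$ which preserves
tensor products. By Proposition \ref{prop:presentation} we obtain a monoidal
functor $\Phi$ from tilting modules to $\cC_k$. On Grothendieck rings it is the
quotient map $R(G)\to R_k(LG)$, since it is correct on the fundamental modules.

We now determine the order $\ell$ of $q_k^2$. A module of non-zero quantum
dimension cannot be killed by $\Phi$. For large $k$ there is a dominant $\la$
with $(\la+\rho,\theta)=\ell_k$. Its character has class zero, so $\la$ lies
outside the alcove. Hence $q_k\ne1$ and $\ell\le\ell_k$.

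Next let $\la$ be dominant with $(\la+\rho,\theta_{q_k})=\ell$. By its class,
$\Phi(\Delta_\la)$ is simple or zero. It cannot be simple: $\Delta_\la$ has
quantum dimension zero, whereas an isomorphism $V\to V^{**}$ of a simple object
in a fusion category has non-zero trace \cite[Proposition 4.8.4]{EGNO}. So all
these $\la$ lie on hyperplanes $(\la+\rho,\beta)\in\ell_k\ZZ$.

For large $\ell$ there are at least $c\,\ell^{r-1}$ such weights, with $c>0$
fixed. Since $\ell\le\ell_k$, only a bounded number of the hyperplanes can
contain any of them. A hyperplane other than $(\la+\rho,\theta_{q_k})=\ell$
contains $O(\ell^{r-2})$ of them. So this wall is itself one of the
hyperplanes. Thus $\ell_k$ divides $\ell$, and $\ell=\ell_k$.

The tilting modules outside the alcove now have class zero, so $\Phi$ kills
them. It descends to a monoidal functor $\cC(\g,q_k)\to\cC_k$ which is
bijective on simple objects, and is therefore an equivalence. By Remark
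\ref{rem:choice} the argument applies to each of $\pm q^{\pm1}$. So almost all
$\cC_k$ have the stated property, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The proof of Proposition \ref{prop:braided} applies unchanged at large level.
So (2) follows from Theorem \ref{thm:finite}.

For (1), consider unitary categories $\cC_k$ with $k\to\infty$. In orthonormal
bases their associators are unitary matrices. The standard solutions of the
conjugate equations for $V_\la$ are bounded, since its Frobenius-Perron
dimension is at most the classical one. Along a subsequence these data converge
to those of a unitary category of type $G$. By Proposition \ref{prop:unitary},
$\tau_i(\cC_k)$ has a non-zero limit. It follows that all unitary categories of
sufficiently large level are non-degenerate, and Theorem \ref{thm:finite}
applies to them.

Write $p=e^{it}$ with $|t|\le\pi$. The object $V_\theta$ has degree zero in
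$P/Q$, so twisting does not affect it. Its quantum dimension is
\[
D(t)=r+2\sum_{\beta>0}\cos\bigl((\rho,\beta)t\bigr).
\]
By unitarity, $|D(t)|$ is the Frobenius-Perron dimension $D(2\pi/\ell_k)$,
which tends to $\dim\g$. As $(\rho,\beta)=1$ for a short simple root, $t$ tends
to zero. Near zero, $D$ is strictly decreasing in $|t|$. Hence
$t=\pm2\pi/\ell_k$ for large $k$, and we may take $q=e^{\pi i/\ell_k}$.
\end{proof}

We close with the two extreme cases, the smallest group and $E_8$.

\subsection{An example for $G=SU(2)$}

In $\Rep U_q\mathfrak{sl}_2$ the image of $e_1$ on $Y_3$ is spanned by
$f-(q+q^{-1})t'+t$. The recurrence of Proposition \ref{prop:recurrence} is
\[
c_{n+2}-(q+q^{-1})c_{n+1}+c_n=0 .
\]
Its solution $q^n$ gives the coproduct, and its solution $[n]_q$ gives the
commutator \eqref{eq:EF}.

The linear span of the category of $\mathfrak{sl}_2$-crystals is also a
category of type $SU(2)$. There $e_1e_2=0$, and duals do not exist. So Theorem
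\ref{thm:generic} fails if the non-degeneracy hypothesis is simply omitted.

\subsection{An example for $G=E_8$}

Here $P=Q$, so there are no twists, and $\ell_k=k+30$. The invariant
$\tau_i=(2+p+p^{-1})^{-1}$ determines $p$ up to inversion. For large $k$ there
are therefore exactly $\varphi(k+30)/2$ fusion categories which admit a braiding
and have the fusion rules of the symmetric $D$-branes, where $\varphi$ is
Euler's function.

The only unitary fusion category with these fusion rules is $\Rep^k(LE_8)$. The
same holds for $F_4$ and $G_2$. For these three groups, at large level, every
unitary categorification of the twisted K-theory ring with its canonical basis
admits the modular braiding of Chern-Simons theory.

\end{document}
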